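\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pt}[1]{\par\medskip\noindent\textbf{-#1-}\ }
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bib}[1]{\par\smallskip\noindent[#1] }

\begin{document}

\title{Tunnelling and large order behaviour of the semi-classical expansion of the partition function of the $\phi^4_2$ field\thanks{\textbf{Keywords:} semi-classical expansion, Borel summation, false vacuum, instanton, Lipatov asymptotics, cluster expansion; \textbf{A.M.S. subject classification:} 81T08, 81Q20, 81T15, 30E15.}}
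\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be the vacuum energy density of the two dimensional $\phi^4$ field in infinite volume. We prove that the imaginary part of $E$ at small negative coupling is given by the Callan--Coleman formula, determinant included. We deduce Lipatov's asymptotic formula, with its constant, for the coefficients of the perturbation series.
\end{abstract}

\section{Introduction}

\pt{1} Let $h,L>0$. The operator
\[
H:=\int_{\R/L\mathbb Z}\Bigl(-\frac{h^2}{2}\frac{\delta^2}{\delta\phi(x)^2}+\frac12\phi'(x)^2+\frac12\phi(x)^2+\frac14:\!\phi(x)^4\!:\Bigr)dx
\]
is an anharmonic oscillator with infinitely many degrees of freedom. Its partition function $\operatorname{Tr}e^{-LH/h}$, divided by that of its harmonic part, is a Gaussian integral $Z_L(h)$, defined in Section \ref{s2}. The limit
\[
E(h):=-\lim_{L\to\infty}L^{-2}\log Z_L(h)
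\]
is the ground state energy per unit length, divided by $h$. It has a divergent expansion
\begin{equation}\label{series}
E(h)\sim a_2h^2+a_3h^3+\cdots,
\end{equation}
where $a_k$ is the sum of the connected vacuum Feynman graphs with $k$ vertices.

Changing $h$ into $-h$ amounts to replacing the potential by $\frac12\phi^2-\frac14\phi^4$. The origin is then a false vacuum, which decays by tunnelling. The decay is described by the bounce $Q$, the positive radial solution of $-\Delta Q+Q=Q^3$ on $\R^2$. Let $S$ be its action and let $D$ be the renormalized determinant of the fluctuations around it. Semi-classical arguments going back to 1977 predict that
\begin{align}
\im E(he^{i\pi})&\sim\frac{S}{2\pi h\sqrt D}\,e^{-S/h}&&(h\to0^+),\label{CC}\\
a_k&\sim(-1)^{k+1}\frac{k!}{2\pi^2\sqrt D\,S^k}&&(k\to\infty).\label{Lip}
\end{align}
The purpose of this paper is to prove these two formulas (Theorem \ref{main}).

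\pt{2} To what extent is a quantum quantity determined by classical data? For small perturbations of the harmonic oscillator on $\R^\nu$, Harg\'e [Ha] shows that the partition function is the Borel sum of its $h$-expansion. His hypotheses exclude tunnelling, and they exclude the large times needed to reach the ground state energy. He points out that the other critical points must play a role there. Formulas (\ref{CC}) and (\ref{Lip}) describe this role in a field theory: the bounce produces the first singularity of the Borel transform, and it fixes both its position and its strength.

For one degree of freedom, the analogous formulas are due to Bender and Wu [B-W]. They were proved by Harrell and Simon [H-S]; see also [D-D-P]. These proofs rest on ordinary differential equations. In field theory, (\ref{CC}) is the formula of Langer [La] and of Callan and Coleman [C-C]. Formula (\ref{Lip}) comes from the method of Lipatov [Li], developed in [B-L-Z, B-P]. It is a standard input in the numerical resummation of perturbation series, see for instance [S-S-V].

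The rigorous results known to us are the following. Borel summability of $\phi^4_2$ perturbation theory is due to Eckmann, Magnen and S\'en\'eor [E-M-S]. Rivasseau and Wang [R-W] obtain a cardioid of analyticity in finite volume. The exponential rate of growth of $a_k/k!$ was obtained by Spencer [Sp] on the lattice and by Breen [Br] for $\phi^4_2$; Magnen and Rivasseau [M-R] treat $\phi^4_3$. The result of Breen, which is the closest to ours, determines $a_k$ up to a factor $e^{o(k)}$. Sharp Laplace asymptotics with renormalized determinants are known for the stable double well on a fixed torus [B-D-W, G-S-T]. To our knowledge, neither (\ref{CC}) nor (\ref{Lip}) has been proved for an interacting continuum field theory in infinite volume.

\pt{3} Let us say what is, and what is not, proved.
\begin{itemize}
\item There is no cutoff. The volume is sent to infinity first, and $h$ is sent to $0$ afterwards.
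\item As in [La, C-C], the energy of the false vacuum is defined by analytic continuation in the coupling constant. We do not study real time evolution.
\item We obtain leading terms, for the vacuum energy. We do not treat higher corrections, correlation functions or dimension three.
\end{itemize}

\pt{4} The proof has four steps.

We first expand the field in a Haar basis and write each Gaussian coordinate as a bounded part plus an excess. Only the excess is rotated into the complex plane. This continues $Z_L$ to negative coupling by means of a finite complex measure, although the Gaussian measure itself cannot be rotated.

A cluster expansion then shows that the finite size error is $O(e^{-\kappa L})$. It is therefore negligible with respect to $e^{-S/h}$ when $L$ is a large multiple of $1/h$. In such a volume the perturbative part of $\log Z_L$ is still bounded. For this reason no cluster expansion around the bounce is needed.

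Next we integrate over the amplitude of the excess. This is a one dimensional integral, whose imaginary part is positive and is given by one saddle point. Hence $\im Z_L$ is, up to a negligible term, the integral of a positive function.

Finally this integral is evaluated by the Laplace method near the manifold of bounces.

Several ingredients are classical. Integrating separately over an amplitude, and using collective coordinates, go back to [La, Li, B-L-Z]. Lemma \ref{nelson} adapts Nelson's stability argument (see [Si]). Phase cell coordinates and finite range kernels are familiar from [B-F, B-G-M].

\section{Notation and main results}\label{s2}

Let $\T_L:=\R^2/L\mathbb Z^2$. Let $\psi$ be the centred Gaussian field on $\T_L$ with covariance $(1-\Delta)^{-1}$. For $\lambda>0$, let
\[
U:=\frac14\int_{\T_L}:\!\psi^4\!:dx,\qquad Z_L(\lambda):=\E\,e^{-\lambda U},\qquad E_L(\lambda):=-L^{-2}\log Z_L(\lambda),
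\]
where the Wick product refers to the covariance of $\psi$. The limit $E:=\lim_{L\to\infty}E_L$ exists and is the usual vacuum energy density [G-R-S]. As $\lambda\to0^+$, it admits the Feynman series $\sum a_k\lambda^k$ as an asymptotic expansion [Di, E-M-S].

The following auxiliary statement gives a meaning to $E(he^{\pm i\pi})$. Sectors are taken on the Riemann surface of the logarithm.

\begin{proposition}\label{cont}
There exist $\lambda_0,\kappa_0,C>0$ and an integer $L_0\geqslant1$ such that $E$ and $E_L$, for $L\in L_0\mathbb N^*$, extend holomorphically to the sector $0<|\lambda|<\lambda_0$, $|\arg\lambda|<9\pi/8$, and satisfy there
\[
|E|\leqslant C,\qquad |E-E_L|\leqslant Ce^{-\kappa_0L}.
\]
\end{proposition}

\begin{definition}
Let $Q$ be the positive radial solution in $H^1(\R^2)$ of $-\Delta Q+Q=Q^3$. Let
\[
S:=\int_{\R^2}\Bigl(\frac12|\nabla Q|^2+\frac12Q^2-\frac14Q^4\Bigr)dx,\qquad
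D:=\lim_{\varepsilon\to0^+}\varepsilon^{-2}\bigl|\det\nolimits_2\bigl(1-3Q(1+\varepsilon-\Delta)^{-1}Q\bigr)\bigr|.
\]
Here $\det_2(1-K):=\prod(1-\mu)e^{\mu}$, the product running over the eigenvalues of the Hilbert--Schmidt operator $K$.
\end{definition}

Thus $D$ is the Wick renormalized value of $|\det'(1-\Delta-3Q^2)/\det(1-\Delta)|$, the prime indicating that the two zero modes are omitted. One has $0<D<\infty$ (Lemma \ref{bounce}). Numerically $S\approx5.85$. Our main result is the following.

\begin{theorem}\label{main}
As $h\to0^+$,
\begin{equation}\label{main1}
\im E(he^{\pm i\pi})=\pm\frac{S}{2\pi h\sqrt D}\,e^{-S/h}\bigl(1+o(1)\bigr).
\end{equation}
As $k\to\infty$,
\begin{equation}\label{main2}
a_k=(-1)^{k+1}\frac{k!}{2\pi^2\sqrt D\,S^k}\bigl(1+o(1)\bigr).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
The Borel transform $\hat E(\sigma):=\sum a_k\sigma^k/k!$ has radius of convergence $S$, and
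\[
\lim_{\sigma\downarrow-S}(S+\sigma)\hat E(\sigma)=-\frac{S}{2\pi^2\sqrt D}.
\]
If $\lambda\to0^+$ and $N:=\lfloor S/\lambda\rfloor$, then
\[
E(\lambda)-\sum_{k<N}a_k\lambda^k\sim\frac12a_N\lambda^N\sim(-1)^{N+1}\frac{(2\pi S/\lambda)^{1/2}}{4\pi^2\sqrt D}\,e^{-S/\lambda}.
\]
\end{corollary}

\begin{remark}
The decay rate per unit length is $2|\im E|$. By (\ref{main1}), each of the two bounces $\pm Q$ contributes $\frac{S}{2\pi h}D^{-1/2}e^{-S/h}$ to it. This is the expression given in [C-C].
\end{remark}

From now on $L$ is an integer. The letters $C$ and $\kappa$ denote positive constants which may change from line to line. We write $\|\cdot\|$ for the norm of $L^2(\T_L)$ or $\ell^2$, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. The pairing $\la\cdot,\cdot\ra$ is bilinear.

\section{Gaussian preliminary statements}

\subsection{Coordinates and Wick powers}

Let $(w_j)$ be the orthonormal Haar basis of $L^2(\T_L)$. The functions of level $|j|=0$ are the indicators of the unit cells. Those of level $|j|=k\geqslant1$ have mean zero and are supported in dyadic squares of side $2^{1-k}$. Let $x_j$ be the centre of the support of $w_j$. We identify a sequence $t=(t_j)$ with $\sum t_jw_j$, and we denote by $\Pi_M$ the projection on the levels $\leqslant M$. Under $\PP$, the $t_j$ are independent standard Gaussian variables.

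Let $q$ be the convolution on $\T_L$ by the periodization of one of the kernels
\[
q_\infty(x):=\frac{e^{-|x|}}{2\pi|x|},\qquad q_\ell(x):=\theta(x/\ell)\,q_\infty(x)\quad(\ell\geqslant1).
\]
Here $\theta$ is smooth, radial, equal to $1$ near $0$ and supported in $|x|\leqslant1/2$. The first choice gives $q=(1-\Delta)^{-1/2}$, so that $qt$ has the law of $\psi$. The second one is used only in Subsection \ref{cluster}. The constants of this section and of Lemma \ref{nelson} do not depend on this choice, nor on $L$.

Let $e_j:=qw_j$. The kernels and their gradients are bounded by $C|x|^{-1}e^{-2|x|/3}$ and $C|x|^{-2}e^{-2|x|/3}$. Using the mean zero property we get
\[
|e_j(x)|\leqslant C\bigl(1+2^{|j|}|x-x_j|\bigr)^{-2}e^{-|x-x_j|/2}.
\]
Summing over a level gives
\begin{equation}\label{sums}
\sum_{|j|=k}|e_j(x)|\leqslant C(1+k),\qquad\sum_{|j|=k}|e_j(x)e_j(y)|\leqslant\frac{Ce^{-|x-y|/2}}{1+2^k|x-y|}.
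\end{equation}

The field $\psi_M:=q\Pi_Mt$ has covariance $\gamma_M(x,y):=\sum_{|j|\leqslant M}e_j(x)e_j(y)$, and $\gamma_M(x,x)\leqslant C(1+M)$. For $1\leqslant k\leqslant4$, let $P_{k,M}(t)$ be the $k$-th Wick power of $\psi_M$. It is a polynomial in $t$, which can be evaluated at complex points. With $P_{0,M}:=1$,
\begin{equation}\label{binom}
P_{k,M}(t+t')=\sum_{i=0}^k\binom ki P_{k-i,M}(t)\,(q\Pi_Mt')^i.
\end{equation}
By convention $P_{k,-1}=0$ for $k\geqslant1$.

\begin{lemma}\label{wick}
For $-1\leqslant M\leqslant M'$, $1\leqslant k\leqslant4$ and $8/7\leqslant s\leqslant2$,
\[
\|\la P_{k,M'}-P_{k,M},f\ra\|_2\leqslant C2^{-M/8}\|f\|_{L^s}.
\]
\end{lemma}

\begin{proof}
For real $f$, the square of the left hand side is $k!\iint f(x)f(y)(\gamma_{M'}^k-\gamma_M^k)\,dx\,dy$. By (\ref{sums}),
\[
|\gamma_{M'}^k-\gamma_M^k|\leqslant C2^{-M/4}|x-y|^{-1/3}e^{-|x-y|/4}.
\]
This kernel is in $L^1\cap L^4$, and Young's inequality applies.
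\end{proof}

The limit $P_k$ of the martingale $P_{k,M}$ is the usual Wick power of $qt$.

\subsection{Bounded part and excess}

Let $R\geqslant1$ and $R_j:=R(1+|j|)$. We write $t=c+v$, where
\[
c_j=c_j(t):=\max\bigl(-R_j,\min(t_j,R_j)\bigr),\qquad v_j=v_j(t):=t_j-c_j.
\]
The maps $t_j\mapsto c_j$ and $t_j\mapsto v_j$ are $1$-Lipschitz. The set $J:=\{j\mid v_j\neq0\}$ is almost surely finite. By (\ref{sums}),
\begin{equation}\label{sup}
|q\Pi_Mc|\leqslant CR(1+M)^3.
\end{equation}
For a union $Y$ of unit cells, of area $|Y|$, let $\Sigma_Y:=\sum_{j\in J,\,x_j\in Y}t_j^2$. Let $\Sigma:=\Sigma_{\T_L}$. Then
\begin{equation}\label{sigma}
\Sigma\geqslant R^2|J|+2\la c,v\ra+\|v\|^2,\qquad\la c,v\ra\geqslant\|v\|_{\ell^1}.
\end{equation}
Let $\gamma\in\,]0,1/2[$. The contribution of the index $j$ to the expectation below is at most $1+(2\gamma)^{-1/2}e^{-\gamma R_j^2}$. Hence, for $R\geqslant R(\gamma)$,
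\begin{equation}\label{expsigma}
\E\,e^{(\frac12-\gamma)\Sigma_Y}\leqslant\exp\bigl(|Y|e^{-\gamma R^2/2}\bigr).
\end{equation}
We say that $R$ is \emph{large for} $Y$ if $\E\exp(\frac{24}{49}\Sigma_Y)\leqslant2$.

\begin{lemma}\label{moments}
Let $F$ be a polynomial of degree $d\leqslant4$ in the variables $t_j$, $x_j\in Y$. Let $R$ be large for $Y$. Then, for $z\in\mathbb C$, $|z|\leqslant1$, and $p\geqslant2$,
\[
\|F(c+zv)\|_p\leqslant Cp^{d/2}\|F(t)\|_2.
\]
\end{lemma}

\begin{proof}
Since $c+zv=t+(z-1)v$, the Taylor formula gives
\[
|F(c+zv)|\leqslant\sum_{m\leqslant d}|\nabla^mF(t)|\,(2\Sigma_Y^{1/2})^m,
\]
where $|\cdot|$ is the Hilbert--Schmidt norm. The Hermite expansion shows that the $L^2$ norm of $|\nabla^mF|$ is at most $C\|F\|_2$. By hypercontractivity its $L^{2p}$ norm is at most $Cp^{(d-m)/2}\|F\|_2$. Finally $\|\Sigma_Y^{1/2}\|_{8p}\leqslant Cp^{1/2}$.
\end{proof}

By the two lemmas, $\la P_{k,M}(c+zv),f\ra$ converges almost surely and in every $L^p$. We denote the limit by $\la P_k(c+zv),f\ra$. For a distribution $P$ on $\T_L$, let
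\[
\|P\|_*:=\sup\bigl\{|\la P,f\ra|\ \big|\ \|f\|_{W^{1,1}}\leqslant1\bigr\}.
\]
Then $\|P\|_*\leqslant\|P\|_{L^\infty}$. Moreover $(1-\Delta)^{1/4}f=(1-\Delta)^{-3/4}(f-\operatorname{div}\nabla f)$, and the kernels of $(1-\Delta)^{-3/4}$ and $\nabla(1-\Delta)^{-3/4}$ are in $L^{8/7}$. Hence $\|P\|_*\leqslant C\|(1-\Delta)^{-1/4}P\|_{L^8}$. The kernel of $(1-\Delta)^{-1/4}$ is also in $L^{8/7}$. Therefore, if $R$ is large for $\T_L$ and $p\geqslant8$, the two lemmas give
\begin{equation}\label{star}
\bigl\|\,\|P_k(c)-P_{k,M}(c)\|_*\bigr\|_p\leqslant Cp^2L^{1/4}2^{-M/8}.
\end{equation}

\section{A deformation formula}

For $|\arg\lambda|<9\pi/8$, let
\[
\beta:=-\tfrac15\arg\lambda,\qquad\eta:=c+e^{i\beta}v,\qquad\Theta_Y:=\prod_{j\in J,\,x_j\in Y}e^{i\beta}e^{(t_j^2-\eta_j^2)/2},\qquad\Theta:=\Theta_{\T_L}.
\]
Since $c_jv_j\geqslant0$, one has $\re\eta_j^2\geqslant t_j^2\cos2\beta\geqslant t_j^2/7$. Hence
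\begin{equation}\label{theta}
|\Theta_Y|\leqslant e^{3\Sigma_Y/7},
\end{equation}
and $\|\Theta_Y\|_{8/7}\leqslant2$ if $R$ is large for $Y$. For $\omega\in\mathbb C$, $|\omega|\leqslant1$, and $M\leqslant\infty$, let
\[
U_{Y,M}:=\frac14\int_Y\bigl(P_{4,M}-6\omega P_{2,M}+3\omega^2\bigr)dx,\qquad U_Y:=U_{Y,\infty}.
\]
The parameter $\omega$ shifts the Wick constant. For $q=q_\infty$ and $\omega=0$ one has $U_{\T_L}=U$.

\begin{lemma}\label{nelson}
Let $R$ be large for a region carrying all the variables on which $U_Y$ depends. Then, for $M\leqslant\infty$ and $p\geqslant2$,
\[
\|U_{Y,M}(\eta)\|_p\leqslant Cp^2|Y|,\qquad\|e^{-\lambda U_{Y,M}(\eta)}\|_p\leqslant C\exp\bigl(Cp\,(|\lambda||Y|R^4)^2\bigr).
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemmas \ref{wick} and \ref{moments}. The same lemmas show that
\[
\mathcal N:=|Y|^{-1}\sum_{N\geqslant1}2^{N/16}|U_{Y,N}(\eta)-U_{Y,N-1}(\eta)|
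\]
satisfies $\|\mathcal N\|_p\leqslant Cp^2$. Thus $\E\exp(\kappa\mathcal N^{1/2})\leqslant C$.

The function $q\Pi_N\eta$ is the sum of $e^{i\beta}$ times a real function and of a function bounded by (\ref{sup}). Since $|\arg\lambda+4\beta|<\pi/4$, Young's inequality gives, at every real point $t$,
\begin{equation}\label{lower}
\re\lambda U_{Y,N}(\eta)\geqslant-C|\lambda||Y|R^4(1+N)^{12}.
\end{equation}
For $N\leqslant M$ one has $|U_{Y,M}(\eta)-U_{Y,N}(\eta)|\leqslant|Y|2^{-N/16}\mathcal N$. We take for $N$ the minimum of $M$ and $\lceil16\log_2(2+\mathcal N)\rceil$, and obtain
\[
\re\lambda U_{Y,M}(\eta)\geqslant-C|\lambda||Y|R^4(1+\mathcal N^{1/4}).
\]
The second bound follows, because $s\mathcal N^{1/4}\leqslant\kappa\mathcal N^{1/2}+Cs^2$.
\end{proof}

\begin{proposition}\label{deform}
Let $q=q_\infty$ and $\omega=0$. The function $Z_L$ extends holomorphically to $|\arg\lambda|<9\pi/8$ and tends to $1$ when $\lambda\to0$ in this sector. If $R$ is large for $\T_L$, then
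\begin{equation}\label{deformula}
Z_L(\lambda)=\E\bigl[\Theta\,e^{-\lambda U(\eta)}\bigr].
\end{equation}
\end{proposition}

\begin{proof}
Let $M<\infty$ and let $d$ be the rank of $\Pi_M$. Consider
\[
(2\pi)^{-d/2}\int_{e^{i\beta'}\R^d}e^{-\la z,z\ra/2-\lambda U_{\T_L,M}(z)}\,dz,\qquad|\beta'|<\frac\pi4,\quad|\arg\lambda+4\beta'|<\frac\pi2.
\]
Within a bounded distance of $e^{i\beta'}\R^d$, the function $\re\lambda U_{\T_L,M}$ is bounded below, as in (\ref{lower}), and the Gaussian factor decays. By Cauchy's theorem the integral does not depend on $\beta'$, and it is holomorphic in $\lambda$. For $\beta'=\beta$, each line $e^{i\beta}\R$ may be replaced by the broken line $t_j\mapsto\eta_j$. This gives (\ref{deformula}) with the cutoff $M$.

By (\ref{theta}) and Lemma \ref{nelson}, the integrands are bounded in $L^{9/8}$, uniformly in $M$ and for bounded $\lambda$. We can thus let $M\to\infty$, and the limit is holomorphic. The same bound allows us to let $\lambda\to0$, and $\E\,\Theta=1$ by Cauchy's theorem.
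\end{proof}

\begin{remark}\label{variant}
The same proof shows that $\E[\Theta\exp(-\lambda U_{Y,M}(\eta)-\frac12\la\Pi_M\eta,r\Pi_M\eta\ra)]$ is holomorphic in $(\lambda,\omega)$, for both choices of $q$, for every $Y$ and for every real operator $r$ of norm less than $1$.
\end{remark}

\section{Reduction to a positive integral}\label{s5}

In this section and in the next one, $q=q_\infty$ and $\omega=0$. Thus $\|qf\|_{H^1}=\|f\|$. We fix $A\geqslant1$ and we let $h\to0^+$, with
\[
1\leqslant L\leqslant A/h,\qquad R:=h^{-1/40},\qquad M_0:=\lceil\log^2h\rceil,\qquad Z:=Z_L(he^{-i\pi}).
\]
So $\beta=\pi/5$. Estimates may depend on $A$ and are uniform in $L$. For every fixed $\gamma$, the right hand side of (\ref{expsigma}) tends to $1$. Moreover
\begin{equation}\label{typical}
\PP\bigl(|t_j|>R_j/2\text{ for some }j\bigr)=O(h^\infty).
\end{equation}

\subsection{The bounded part}

\begin{definition}
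We say that $c$ is \emph{regular} if $\|P_k(c)-P_{k,M_0}(c)\|_*\leqslant h^3$ for $1\leqslant k\leqslant4$. We say that it is \emph{admissible} if moreover $|J|\leqslant h^{-39/40}$. We set
\[
X:=hU_{\T_L,M_0}(c).
\]
\end{definition}

Almost surely $J=\{j\mid|c_j|=R_j\}$, so admissibility is a property of $c$. By (\ref{star}) with $p=h^{-4}$,
\begin{equation}\label{irregular}
\PP(c\text{ is not regular})\leqslant e^{-h^{-4}}.
\end{equation}
By (\ref{sup}), $|P_{k,M_0}(c)|\leqslant\frac12h^{-1/10}$ for $k\leqslant3$, and $|X|\leqslant h^{-3/2}$. For regular $c$ we therefore have
\begin{equation}\label{regular}
\|P_k(c)\|_*\leqslant h^{-1/10}\quad(k\leqslant3),\qquad hU(c)=X+o(1).
\end{equation}

Let $c$ be regular and let $u$ be a real sequence with finite support. By (\ref{binom}), for $\tau\in\mathbb C$,
\begin{equation}\label{expand}
hU(c+\tau u)=hU(c)+m_1\tau+m_2\tau^2+m_3\tau^3+\tfrac14b\tau^4,\qquad b:=h\int(qu)^4,
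\end{equation}
with $m_1=h\la P_3(c),qu\ra$, $m_2=\frac32h\la P_2(c),(qu)^2\ra$ and $m_3=h\la P_1(c),(qu)^3\ra$. One has $\|e_j\|_{W^{1,1}}\leqslant C$, because $\|e_j\|_{H^1}=1$ and $e_j,\nabla e_j$ decay exponentially away from $x_j$. Also $\|f^2\|_{W^{1,1}}\leqslant C\|f\|_{H^1}^2$ and $\|f^3\|_{W^{1,1}}\leqslant C\|f\|_{L^4}^2\|f\|_{H^1}$. Hence
\begin{equation}\label{coeff}
|m_1|\leqslant h^{1/4}\|u\|_{\ell^1},\qquad|m_2|\leqslant h^{1/4}\|u\|^2,\qquad|m_3|\leqslant h^{1/4}b^{1/2}\|u\|.
\end{equation}

The next lemma is the place where the order of magnitude of $L$ matters.

\begin{lemma}\label{background}
For every $p\geqslant1$, $\|e^X\|_p$ stays bounded as $h\to0$. Moreover $\E\,e^X\geqslant1-o(1)$.
\end{lemma}

\begin{proof}
Let $F:=hU_{\T_L,M_0}$ and $\Gamma:=\|(\nabla F)(c)\|^2$, so that $X=F(c)$. By Lemma \ref{wick},
\[
\E F(t)=0,\qquad\E\|\nabla F(t)\|^2=4\E F(t)^2\leqslant Ch^2L^2\leqslant C.
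\]
The variables $X$ and $\Gamma$ are bounded by $h^{-3/2}$, and $c=t$ outside the event (\ref{typical}). Hence $\E X\to0$ and $\E\,\Gamma\leqslant C$. Jensen's inequality gives the second assertion.

The Hessian of $F$ at $c$ is $3h\,\Pi_{M_0}qP_{2,M_0}(c)q\Pi_{M_0}$, of norm at most $h^{1/2}$. Since $t\mapsto c$ is $1$-Lipschitz, the gradients with respect to $t$ satisfy $\|\nabla X\|^2\leqslant\Gamma$ and $\|\nabla\Gamma\|^2\leqslant4h\Gamma$. We use the inequality of Bobkov and G\"otze [B-G]: for a Lipschitz function $G$ of finitely many standard Gaussian variables,
\[
\E\,e^{G-\E G}\leqslant\E\,e^{\|\nabla G\|^2}.
\]
Take $G=p^2\Gamma$. If $8hp^2\leqslant1$, we get $\E e^{p^2\Gamma}\leqslant e^{p^2\E\Gamma}(\E e^{p^2\Gamma})^{1/2}$, that is $\E e^{p^2\Gamma}\leqslant e^{2p^2\E\Gamma}$. Now $G=pX$ gives $\E e^{pX}\leqslant e^{p\E X+2p^2\E\Gamma}$.
\end{proof}

By (\ref{expsigma}) and H\"older's inequality, for every fixed $\gamma>0$,
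\begin{equation}\label{joint}
\E\,e^{X+(\frac12-\gamma)\Sigma}=O(1).
\end{equation}

\begin{lemma}\label{realpart}
One has $Z=\E\,e^X+o(1)$. The contribution to (\ref{deformula}) of the event where $c$ is not admissible is $O(\exp(-\kappa h^{-41/40}))$.
\end{lemma}

\begin{proof}
Lemma \ref{nelson} gives $\|e^{hU(\eta)}\|_{16}\leqslant e^{h^{-3}}$. By (\ref{theta}) and (\ref{irregular}), the irregular $c$ contribute $O(e^{-\kappa h^{-4}})$.

Let $c$ be regular. Since $\cos4\beta<0$, formulas (\ref{expand}), (\ref{coeff}) and (\ref{sigma}) give
\[
\re hU(\eta)\leqslant X+1+Ch^{1/4}\Sigma.
\]
By (\ref{theta}) and (\ref{joint}), the event where $c$ is regular and $\Sigma\geqslant s$ contributes $O(e^{-s/100})$. If $|J|>h^{-39/40}$ then $\Sigma\geqslant h^{-41/40}$, whence the second assertion. If $v\neq0$ then $\Sigma\geqslant R^2$. If $v=0$ the integrand is $e^{X+o(1)}$. This proves the first assertion.
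\end{proof}

\subsection{Integration along rays}

Given $c$, with $n:=|J|\geqslant1$, the vector $v$ has a density proportional to $e^{-\la c,v\ra-\|v\|^2/2}$ on an orthant of $\R^J$. We write $v=\tau u$ with $\tau>0$ and $\|u\|=1$, and we call $(c,u)$ a \emph{ray}. Let
\[
\alpha:=\la c,u\ra\geqslant\|u\|_{\ell^1},\qquad\varphi(\tau):=\alpha\tau+\tfrac12\tau^2-hU(c+\tau u)-(n-1)\log\tau.
\]
Polar coordinates provide a positive measure $\mathfrak m$ on the set of rays such that, for $F\geqslant0$,
\begin{equation}\label{polar}
\E\bigl[F(t)e^{hU(t)}1_{v\neq0}\bigr]=\int d\mathfrak m(c,u)\int_0^\infty F(c+\tau u)e^{-\varphi(\tau)}d\tau.
\end{equation}
By the definition of $\Theta$, the contribution of a ray to (\ref{deformula}) is the integral of the entire function $e^{-\varphi}$ along the half-line $e^{i\pi/5}\R^+$. Let
\[
\mathcal I(c,u):=\im\int_0^{e^{i\pi/5}\infty}e^{-\varphi(\tau)}d\tau.
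\]
The integrand in (\ref{deformula}) is real when $v=0$. By Lemma \ref{realpart},
\begin{equation}\label{imZ}
\im Z=\int_{c\text{ admissible}}\mathcal I\,d\mathfrak m+O\bigl(e^{-\kappa h^{-41/40}}\bigr).
\end{equation}

Let $b$ be as in (\ref{expand}). The Sobolev inequality gives $0<b\leqslant Ch$. Let $\tau_0$ be the positive root of $\alpha+\tau=b\tau^3$, and let $\Lambda:=b\tau_0^4$. Then
\begin{equation}\label{tau0}
\Lambda=\alpha\tau_0+\tau_0^2,\qquad\tau_0^2\geqslant1/b\geqslant\kappa/h.
\end{equation}

\begin{lemma}\label{ray}
The following holds uniformly on admissible rays. The function $\varphi$ is strictly concave on $[\frac23\tau_0,2\tau_0]$ and reaches its maximum there at a point $\tau_*=\tau_0(1+o(1))$. If $\tau/\tau_0\to1$, then $\varphi''(\tau)\sim-(2+3\alpha/\tau_0)$. Finally
\[
\mathcal I=\frac12\Bigl(\frac{2\pi}{|\varphi''(\tau_*)|}\Bigr)^{1/2}e^{-\varphi(\tau_*)}\bigl(1+o(1)\bigr).
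\]
In particular
\begin{equation}\label{raybound}
0<\mathcal I\leqslant Ce^{-\varphi(\tau)}\quad\text{for every }\tau\in[\tfrac23\tau_0,2\tau_0].
\end{equation}
\end{lemma}

\begin{proof}
Let $\vartheta:=\alpha\tau_0/\Lambda\in[0,1]$ and
\[
\varphi_0(w):=\vartheta w+\tfrac12(1-\vartheta)w^2-\tfrac14w^4.
\]
One has $b^{1/2}\tau_0^3\leqslant\Lambda$ and $n/\Lambda\leqslant Ch^{1/40}$. By (\ref{expand}) and (\ref{coeff}), the difference $\Lambda^{-1}\varphi(\tau_0w)-\varphi_0(w)$ is a constant plus a real linear combination of $w,w^2,w^3,\log w$ with coefficients $o(1)$. Now $\varphi_0'(1)=0$, $\varphi_0''(1)=-2-\vartheta$, and $\varphi_0''\leqslant-1/3$ on $[2/3,2]$. This proves the assertions about $\tau_*$ and $\varphi''$.

We can then write
\[
\varphi(\tau_*w)-\varphi(\tau_*)=\Lambda\bigl(\varphi_0(w)-\varphi_0(1)+\rho(w)\bigr),
\]
where $\rho$ is a combination of $1,w,\dots,w^4,\log w$ with coefficients $o(1)$, and $\rho(1)=\rho'(1)=0$. The function $e^{-\varphi}$ decays in the sectors $\pi/5\leqslant|\arg\tau|\leqslant\pi/4$. Hence $2i\mathcal I$ is its integral along the hyperbola
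\[
\tau=\tau_*w,\qquad w=(1+is)^{1/2},\quad s\in\R.
\]
On this curve $|\rho(w)|\leqslant o(1)s^2$ and $\re w\geqslant1$, and
\[
\re\bigl(\varphi_0(w)-\varphi_0(1)\bigr)=\vartheta(\re w-1)+\tfrac14s^2\geqslant\tfrac14s^2.
\]
Since $\Lambda\to\infty$, the Laplace method gives the stated equivalent, uniformly in $\vartheta$.
\end{proof}

\section{The contribution of the bounces}

We keep the setting of Section \ref{s5} and we assume in addition that $L\geqslant A/(2h)$. The aim of this section is the following statement.

\begin{proposition}\label{jump}
$\displaystyle\im Z=L^2\frac{S}{2\pi h\sqrt D}\,e^{-S/h}\bigl(\E\,e^X+o(1)\bigr)$.
\end{proposition}

We use Lemma \ref{bounce} of the Appendix, which provides an exact bounce $Q_L$ on $\T_L$. For $x\in\T_L$, let
\[
Q_x:=Q_L(\cdot-x),\qquad\zeta_x:=q^{-1}Q_x=qQ_x^3,\qquad K_x:=3qQ_x^2q.
\]
The symbol $\partial_i$ denotes $\partial/\partial x_i$. The norms $\nu_0:=\|\zeta_x\|$ and $\nu_i:=\|\partial_i\zeta_x\|$ do not depend on $x$. One has $\nu_0^2=4S+O(e^{-\kappa L})$, and $\nu_1,\nu_2$ tend to $\nu:=\|\partial_1Q\|_{H^1}$. The vectors $\zeta_x,\partial_1\zeta_x,\partial_2\zeta_x$ are orthogonal eigenvectors of $K_x$, with eigenvalues $3,1,1$.

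We fix a small $\delta_1>0$, and then $\delta>0$ small with respect to $\delta_1$. An admissible ray is called \emph{near, with sign} $\pm$, if
\[
\alpha\leqslant\delta h^{-1/2}\quad\text{and}\quad\|u\mp\zeta_{x_0}/\nu_0\|\leqslant\delta\text{ for some }x_0.
\]
The two signs exclude each other, since $\la\zeta_x,\zeta_{x'}\ra=\int Q_x^3Q_{x'}\geqslant-o(1)$. They give equal contributions, by the symmetry $t\mapsto-t$. The other admissible rays are called \emph{far}.

\subsection{Far rays}

\begin{lemma}\label{far}
There exists $\kappa>0$, depending on $\delta$, such that $\int_{\rm far}\mathcal I\,d\mathfrak m=O(e^{-(S+\kappa)/h})$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of points $c+\tau u$ with $(c,u)$ far and $\tau_0\leqslant\tau\leqslant\tau_0+1$. By (\ref{raybound}) and (\ref{polar}), the integral is at most $C\,\E[e^{hU}1_\Omega]$. On $\Omega$, (\ref{sigma}) gives $\Sigma\geqslant2\alpha\tau_0+\tau_0^2\geqslant\Lambda$. By (\ref{expand}) and (\ref{coeff}),
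\[
hU\leqslant X+\bigl(\tfrac14+o(1)\bigr)\Lambda\leqslant X+\bigl(\tfrac14+o(1)\bigr)\Sigma.
\]
By (\ref{tau0}), $h\tau_0^2\geqslant1/\int(qu)^4$. By assertion 3 of Lemma \ref{bounce}, this is at least $4S-o(1)$, and it exceeds $4S$ by a fixed amount if the condition on $u$ fails. If the condition on $\alpha$ fails, then $2h\alpha\tau_0\geqslant\kappa\delta$. In both cases $h\Sigma\geqslant4S+\delta'$ on $\Omega$, for some $\delta'>0$. By (\ref{joint}),
\[
\E[e^{hU}1_\Omega]\leqslant C_\gamma\exp\bigl(-(\tfrac14-2\gamma)(4S+\delta')/h\bigr).
\]
It remains to choose $\gamma$ small.
\end{proof}

\subsection{Proof of Proposition \ref{jump}}

By (\ref{imZ}) and Lemma \ref{far}, it suffices to evaluate the integral $\mathcal J$ of $\mathcal I\,d\mathfrak m$ over the near rays with sign $+$. All estimates below are uniform in $x\in\T_L$.

\pt{1} We introduce collective coordinates. Let
\[
\Phi_x(t):=\bigl(\la t,\zeta_x\ra-h^{-1/2}\nu_0^2,\ \la t,\partial_1\zeta_x\ra,\ \la t,\partial_2\zeta_x\ra\bigr)\in\R^3.
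\]
Fix a near ray with sign $+$, and let
\[
G(s,x):=h^{1/2}\Phi_x(c+h^{-1/2}su),\qquad N:=\{(s,x)\mid s>0,\ \|su-\zeta_x\|\leqslant\delta_1\}.
\]
The set $N$ lies between two balls centred at $(\nu_0,x_0)$, of radii $\kappa\delta_1$ and $C\delta_1$. By (\ref{regular}), the function $\la c,\zeta_x\ra=\la P_1(c),Q_x^3\ra$ and its $x$-derivatives are $O(h^{-1/10})$. On the larger ball, $G$ is therefore within $C\delta+o(1)$, in $\mathcal C^1$ norm, of the map obtained for $c=0$ and $u=\zeta_{x_0}/\nu_0$. This last map vanishes at $(\nu_0,x_0)$, its differential there is $\operatorname{diag}(\nu_0,-\nu_1^2,-\nu_2^2)$, and its second derivatives are bounded. Hence $G$ is injective on $N$, and $G(N)$ contains a fixed ball centred at $0$.

Let $\chi\geqslant0$ be continuous on $\R^3$, with compact support and integral $1$. Changing variables, with $s=h^{1/2}\tau$, we get
\[
1=\frac1h\int_{\T_L}dx\int_0^\infty\chi\bigl(\Phi_x(c+\tau u)\bigr)\,\bigl(1_N|\det G'|\bigr)(h^{1/2}\tau,x)\,d\tau.
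\]
We insert this identity in $\mathcal J$ and we use (\ref{polar}):
\begin{equation}\label{J}
\mathcal J=\frac1h\int_{\T_L}\E\bigl[e^{hU(t)}\chi(\Phi_x(t))\,\Xi_x(t)\bigr]dx.
\end{equation}
Here
\[
\Xi_x(c+\tau u):=\mathcal I(c,u)\,e^{\varphi(\tau)}\,\bigl(1_N|\det G'|\bigr)(h^{1/2}\tau,x)
\]
on near rays with sign $+$, and $\Xi_x:=0$ elsewhere. When $\Xi_x\neq0$, both $h^{1/2}\tau$ and $h^{1/2}\tau_0$ equal $\nu_0+O(\delta_1)$. By (\ref{raybound}), $0\leqslant\Xi_x\leqslant C$.

\pt{2} We translate the field. Put $t=y+h^{-1/2}\zeta_x$ and apply the Cameron--Martin formula, so that $y$ is now the standard Gaussian sequence. We expand $U$ by (\ref{binom}). The terms linear in $y$ cancel, because $\zeta_x=qQ_x^3$. The expectation in (\ref{J}) becomes
\begin{equation}\label{shifted}
e^{-\nu_0^2/4h}\,\E\Bigl[\chi(\nu_0\xi_0,\nu_1\xi_1,\nu_2\xi_2)\,e^{\mathcal K+\mathcal R}\,\Xi_x(y+h^{-1/2}\zeta_x)\Bigr],
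\end{equation}
where
\[
\mathcal K:=\tfrac32\la P_2(y),Q_x^2\ra=\tfrac12\sum_{i\geqslant0}\mu_{i,L}(\xi_i^2-1),\qquad\mathcal R:=h^{1/2}\la P_3(y),Q_x\ra+hU(y).
\]
The $\mu_{i,L}$ are the eigenvalues of $K_x$ in decreasing order. The $\xi_i$ are the coordinates of $y$ in an orthonormal eigenbasis which starts with $\zeta_x/\nu_0$, $\partial_1\zeta_x/\nu_1$, $\partial_2\zeta_x/\nu_2$. Notice that $e^{-\nu_0^2/4h}\sim e^{-S/h}$.

A translation by $\pm h^{-1/2}\zeta_x$ changes a probability $p$ into at most $e^{C/h}p^{1/2}$. By (\ref{irregular}), under either law, $c(t)$ and $c(y)$ are both regular outside an event of probability $e^{-\kappa h^{-4}}$. When $\Xi_x\neq0$, one has $\|v(t)\|\leqslant Ch^{-1/2}$, so $hU(t)\leqslant h^{-2}$ by (\ref{expand}). Hence the event where $c(y)$ is irregular is negligible in (\ref{J}), and we discard it.

\pt{3} We prove uniform integrability. Assume $\Xi_x\neq0$. Then $y=c(t)+(v(t)-h^{-1/2}\zeta_x)$. The map $v$ is $1$-Lipschitz and vanishes at $c(t)$. Hence
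\[
\|v(y)\|\leqslant\|v(t)-h^{-1/2}\zeta_x\|\leqslant\delta_1h^{-1/2}.
\]
We expand $\mathcal R$ in powers of $f:=qv(y)$ around $c(y)$. The terms of highest degree satisfy
\[
h^{1/2}\int|Q_x||f|^3+h\int f^4\leqslant C\delta_1\|v(y)\|^2.
\]
The other terms of $hU(y)$ are bounded by (\ref{coeff}). For $i=0,1,2$, (\ref{regular}) gives
\[
h^{1/2}\bigl|\la P_{3-i}(c(y)),Q_xf^i\ra\bigr|\leqslant Ch^{2/5}\|v(y)\|^i.
\]
From now on $X$ and $\Sigma$ are evaluated at $y$. We have obtained
\[
\mathcal R\leqslant X+1+C\delta_1\Sigma,
\]
with $C$ independent of $\delta_1$.

The factor $\chi$ confines $\xi_0,\xi_1,\xi_2$ to a bounded set. For $i\geqslant3$ the $\mu_{i,L}$ stay below a constant less than $1$, and $\sum\mu_{i,L}^2$ is bounded. So $\chi e^{\mathcal K}$ is bounded in $L^p$ for some $p>1$. By Lemma \ref{background} and (\ref{expsigma}), if $\delta_1$ is small, the integrand in (\ref{shifted}) is bounded in $L^{p'}$ for some $p'>1$.

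\pt{4} We compute the limit of $\Xi_x$ in probability. The function $\zeta_x$ is bounded in $W^{1,1}\cap L^\infty$. Its Haar coefficients $\zeta_{x,j}$ therefore satisfy $\sum_{|j|=k}|\zeta_{x,j}|\leqslant C$ and $|\zeta_{x,j}|\leqslant C2^{-|j|}$. Let
\[
I:=\{j\mid|\zeta_{x,j}|>h^{1/2}R_j/2\},\qquad\bar v:=v(h^{-1/2}\zeta_x).
\]
These objects are deterministic. The levels occurring in $I$ are $O(|\log h|)$, and $|I|\leqslant C|\log h|\,h^{-1/2}R^{-1}$. Also $\|h^{1/2}\bar v-\zeta_x\|^2\leqslant C\sum_k\min(2^{-k},h^{1/2}R(1+k))$. Hence
\begin{equation}\label{sparse}
h^{1/2}|I|\to0,\qquad h\sum_{j\in I}R_j^2\to0,\qquad\|h^{1/2}\bar v-\zeta_x\|\to0.
\end{equation}

By (\ref{typical}) we may assume that $|y_j|\leqslant R_j/2$ for all $j$. Then $y=c(y)$, so that $\mathcal R=X+o(1)$. Moreover $J(t)\subset I$, and $d:=v(t)-\bar v$ satisfies $|d_j|\leqslant|y_j|1_{j\in I}$. In particular
\[
h^{1/2}\bigl(\|d\|^2+|\la y,d\ra|\bigr)\leqslant2h^{1/2}\sum_{j\in I}y_j^2\to0
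\]
in probability. Write $v(t)=\tau u$. By (\ref{sparse}), in probability,
\[
\|h^{1/2}v(t)-\zeta_x\|\to0,\qquad h^{1/2}\alpha\to0,\qquad h^{1/2}n\to0,\qquad\la y,u\ra-\xi_0\to0.
\]
So, with probability tending to $1$, the ray of $t$ is near and $(h^{1/2}\tau,x)\in N$. Furthermore $\tau/\tau_0\to1$, $\alpha/\tau_0\to0$ and $|\det G'|-\nu_0\nu^4\to0$.

Let us now locate $\tau$ with respect to $\tau_*$. Using (\ref{binom}) and $\zeta_x=qQ_x^3$,
\begin{align*}
\varphi'(\tau)&=\la t,u\ra-h\la P_3(t),qu\ra-\frac{n-1}\tau\\
&=\la y,u\ra-\la K_xy,u\ra-3h^{1/2}\la P_2(y),Q_xqu\ra-h\la P_3(y),qu\ra-\frac{n-1}\tau.
\end{align*}
By (\ref{regular}), the last three terms are $O(h^{2/5})$, $O(h^{9/10}n^{1/2})$ and $O(h^{1/2}n)$. Since $\E\|K_xy\|^2$ is bounded, $\la K_xy,u\ra-3\xi_0\to0$. Thus $\varphi'(\tau)+2\xi_0\to0$. By Lemma \ref{ray}, $\varphi''\to-2$ between $\tau$ and $\tau_*$. Therefore $\varphi(\tau_*)-\varphi(\tau)-\xi_0^2\to0$, and
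\begin{equation}\label{Xi}
\Xi_x-\frac{\sqrt\pi}2\,\nu_0\nu^4e^{-\xi_0^2}\to0\quad\text{in probability}.
\end{equation}

\pt{5} We separate the bounce from the background. Let
\[
F:=\chi(\nu_0\xi_0,\nu_1\xi_1,\nu_2\xi_2)\,e^{\mathcal K-\xi_0^2}.
\]
By -3- and -4-, the expectation in (\ref{shifted}) is $\frac{\sqrt\pi}2\nu_0\nu^4\,\E[Fe^X]+o(1)$. We claim that
\begin{equation}\label{indep}
\E[Fe^X]=\E F\ \E\,e^X+o(1).
\end{equation}
The sum $\sum_{i>m}\mu_{i,L}^2$ is small when $m$ and $L$ are large. So $F$ is approximated in $L^{p}$, for some $p>1$ and uniformly in $L$, by bounded functions of $\xi_0,\dots,\xi_m$. It suffices to prove (\ref{indep}) for such a function, with $m$ fixed.

Let $f_0,\dots,f_m$ be the corresponding eigenvectors, and let $X'$ be the average of $hU(y)$ over $\xi_0,\dots,\xi_m$. The Gaussian Poincar\'e inequality and Lemma \ref{wick} give
\[
\|hU(y)-X'\|_2^2\leqslant h^2\sum_{i\leqslant m}\E\la P_3(y),qf_i\ra^2\leqslant C(m+1)h^2.
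\]
Hence $X-X'\to0$ in probability, and $X'$ is independent of $\xi_0,\dots,\xi_m$. This gives (\ref{indep}) with $e^X$ replaced by $\min(e^X,T)$, for every $T$. Lemma \ref{background} allows us to let $T\to\infty$.

\pt{6} It remains to compute $\E F$. The three first eigenvalues are $3,1,1$, so the quadratic terms in $\xi_0,\xi_1,\xi_2$ cancel against the Gaussian density. With the notation of Lemma \ref{bounce},
\[
\E F=\frac{e^{-5/2}}{(2\pi)^{3/2}\nu_0\nu_1\nu_2}\prod_{i\geqslant3}\bigl((1-\mu_{i,L})e^{\mu_{i,L}}\bigr)^{-1/2}=\frac{e^{-5/2}D_0^{-1/2}+o(1)}{(2\pi)^{3/2}\nu_0\nu^2}.
\]
Collecting the factors,
\[
\mathcal J=\frac{L^2}h\,e^{-S/h}\,\frac{\nu^2}{4\pi(2e^5D_0)^{1/2}}\bigl(\E\,e^X+o(1)\bigr).
\]
By (\ref{D}), $\nu^2(2e^5D_0)^{-1/2}=SD^{-1/2}$. The two signs give $2\mathcal J$, which proves Proposition \ref{jump}.\qed

\section{Proofs of Proposition \ref{cont} and Theorem \ref{main}}

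\subsection{Proof of Proposition \ref{cont}}\label{cluster}

\pt{1} Let $\ell$ be a large integer, let $q=q_\ell$ and $L\in3\ell\mathbb N^*$. The kernel $g:=q_\infty-q_\ell$ is smooth, and its Schwartz seminorms are $O(e^{-\kappa\ell})$. Let
\[
r:=(1-\Delta)q^2-1=-2(1-\Delta)^{1/2}g+(1-\Delta)g*g.
\]
This is a convolution operator. Its kernel is smooth, supported in $|x|\leqslant\ell$, and bounded by $Ce^{-\kappa\ell}$.

Under the probability proportional to $e^{-\la t,rt\ra/2}\,d\PP$, the field $qt$ has covariance $q^2(1+r)^{-1}=(1-\Delta)^{-1}$. Let $\omega_L$ be the value on the diagonal of the continuous kernel $(1-\Delta)^{-1}-q^2=-(1-\Delta)^{-1}r$ on $\T_L$. It is the difference of the two Wick constants. One has $|\omega_L|\leqslant1/2$ and $\omega_L=\omega_\infty+O(e^{-\kappa L})$. For $\lambda>0$,
\begin{equation}\label{ratio}
Z_L(\lambda)=\frac{\mathcal Z_L(\lambda,\omega_L)}{\mathcal Z_L(0,\omega_L)},\qquad\mathcal Z_L(\lambda,\omega):=\E\bigl[\Theta\,e^{-\lambda U_{\T_L}(\eta)-\la\eta,r\eta\ra/2}\bigr],
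\end{equation}
where we take $\beta=0$ if $\lambda=0$.

\pt{2} Divide $\T_L$ into square blocks $B$ of side $\ell$. Let $B^*$ be the union of $B$ and its eight neighbours, and let
\[
f_B:=\exp\Bigl(-\lambda U_B(\eta)-\frac12\int_B\eta\,r\eta\Bigr)-1.
\]
This function depends only on the variables of $B^*$. Choose $R=R(\ell)$ large for $B^*$. Lemma \ref{moments} with $d=2$ gives $\|\int_B\eta\,r\eta\|_p\leqslant Cp\ell^2e^{-\kappa\ell}$ for all $p\geqslant2$. Together with Lemma \ref{nelson}, this shows the following. Given $\varepsilon>0$, if we choose first $\ell$ large and then $\lambda_0$ small, then
\[
\|f_B\|_{72}\leqslant\varepsilon\qquad(|\lambda|<\lambda_0,\ |\omega|\leqslant1).
\]
The same estimates hold with an ultraviolet cutoff $M$, uniformly in $M$. By Remark \ref{variant}, $\mathcal Z_L$ and the activities below are holomorphic in $(\lambda,\omega)$.

\pt{3} Two blocks are linked if $B^*$ and $B'^*$ have a block in common. A polymer $Y$ is a set of blocks which is connected for this relation, and $\#Y$ is its cardinality. We expand $\prod_B(1+f_B)$ and we use $\E\,\Theta_B=1$. By independence, $\mathcal Z_L$ is the partition function of a gas of mutually unlinked polymers, with activities
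\[
z(Y):=\E\Bigl[\Theta_{Y^*}\prod_{B\in Y}f_B\Bigr],\qquad Y^*:=\bigcup_{B\in Y}B^*.
\]
The blocks split into nine classes within which the $f_B$ are independent. H\"older's inequality and (\ref{theta}) give
\[
|z(Y)|\leqslant\|\Theta_{Y^*}\|_{8/7}\prod_{B\in Y}\|f_B\|_{72}\leqslant(2\varepsilon)^{\#Y}.
\]
At most $C^k$ polymers of cardinality $k$ contain a given block. So, for a small absolute constant $\varepsilon$, the sum of $|z(Y)|e^{2\#Y}$ over the polymers linked to a polymer $Y_0$ is at most $\#Y_0$.

Under this condition, the theorem of Koteck\'y and Preiss [K-P] states that $\mathcal Z_L\neq0$ and that $\log\mathcal Z_L$ is an absolutely convergent sum over clusters of polymers. It also states that the clusters of total cardinality at least $k$ which meet a given block contribute at most $e^{-k}$ in absolute value. The clusters of total cardinality less than $L/(10\ell)$ have the same weights as in the plane, and these weights are translation invariant. Hence
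\[
-L^{-2}\log\mathcal Z_L(\lambda,\omega)=F(\lambda,\omega)+O(e^{-\kappa L}),
\]
where $F$ is bounded and holomorphic. By the Cauchy inequalities, $F$ is uniformly Lipschitz in $\omega$ for $|\omega|\leqslant1/2$. For $\lambda\geqslant0$ and real $\omega$, all these quantities are real. The proposition follows from (\ref{ratio}), with $L_0=3\ell$ and $E(\lambda)=F(\lambda,\omega_\infty)-F(0,\omega_\infty)$.\qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\pt{1} Choose $A\geqslant1$ with $\kappa_0A\geqslant4S$. For small $h$, choose a multiple $L$ of $L_0$ between $A/(2h)$ and $A/h$. By Proposition \ref{cont},
\[
E(he^{-i\pi})=E_L(he^{-i\pi})+O(e^{-2S/h}).
\]
The function $-L^2E_L$ is a continuous logarithm of $Z_L$. For fixed $L$, it tends to $0$ at the vertex of the sector, by Proposition \ref{deform}. Lemmas \ref{background} and \ref{realpart} show that $\re Z_L(h'e^{-i\pi})\geqslant1/2$ for $0<h'\leqslant h$. Hence $-L^2E_L(he^{-i\pi})$ is the principal logarithm of $Z$. By Proposition \ref{jump} and Lemma \ref{realpart},
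\[
\im E_L(he^{-i\pi})=-\frac1{L^2}\arctan\frac{\im Z}{\re Z}=-\frac{S}{2\pi h\sqrt D}\,e^{-S/h}\,\frac{\E\,e^X+o(1)}{\E\,e^X+o(1)}.
\]
Since $\E\,e^X\geqslant1-o(1)$ and $E(\bar\lambda)=\overline{E(\lambda)}$, this proves (\ref{main1}).

\pt{2} Let $h_0<\lambda_0$. The function $E$ is bounded, so the Cauchy formula on the disc $|\lambda|<h_0$, cut along the negative axis, gives
\begin{equation}\label{disp}
E(\lambda)=E_0(\lambda)-\frac1\pi\int_0^{h_0}\frac{\im E(he^{i\pi})}{h+\lambda}\,dh,
\end{equation}
where $E_0$ is holomorphic on the whole disc. We insert the identity
\[
\frac1{h+\lambda}=\sum_{k<N}\frac{(-\lambda)^k}{h^{k+1}}+\frac{(-\lambda)^N}{h^{N+1}}\,\frac1{1+\lambda/h}.
\]
By uniqueness of asymptotic expansions,
\[
a_k=\frac{(-1)^{k+1}}\pi\int_0^{h_0}\im E(he^{i\pi})\,h^{-k-1}dh+O(C^k).
\]
The measure $h^{-k-2}e^{-S/h}dh$ on $]0,\infty[$ has mass $k!\,S^{-k-1}$. Once normalized, it makes $kh/S$ tend to $1$ in probability as $k\to\infty$. So (\ref{main1}) implies (\ref{main2}).

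\pt{3} The assertions on $\hat E$ follow from (\ref{main2}) by Abel summation. The argument of -2-, applied to the remainder, gives
\[
E(\lambda)-\sum_{k<N}a_k\lambda^k=a_N\lambda^N\Bigl(\frac1{1+N\lambda/S}+o(1)\Bigr)\qquad(N\to\infty),
\]
uniformly for $0<\lambda\leqslant h_0/4$. We take $N=\lfloor S/\lambda\rfloor$ and apply Stirling's formula.\qed

\section{Appendix}

We collect the properties of the bounce which were used above. The following facts are classical.
\begin{itemize}
\item The function $Q$ exists, is unique and smooth, and decays exponentially with all its derivatives. The operator $1-\Delta-3Q^2$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1Q$ and $\partial_2Q$ [Kw, C-G-N-T].
\item The equation and the Pohozaev identity give $\|Q\|_{H^1}^2=\int Q^4=4S$ and $\int(\partial_1Q)^2=S$.
\item On the unit sphere of $H^1(\R^2)$, the maximum of $\int f^4$ is $1/(4S)$. It is reached exactly at the translates of $\pm Q/\|Q\|_{H^1}$, and maximizing sequences are relatively compact up to translations [Kw, Lio].
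\end{itemize}

\begin{lemma}\label{bounce}
\begin{enumerate}
\item The operator $K:=3Q(1-\Delta)^{-1}Q$ is non-negative and Hilbert--Schmidt. Its eigenvalues are $\mu_0=3$, $\mu_1=\mu_2=1>\mu_3\geqslant\cdots$. With $\nu=\|\partial_1Q\|_{H^1}$,
\begin{equation}\label{D}
D=2e^5S^2\nu^{-4}D_0,\qquad D_0:=\prod_{i\geqslant3}(1-\mu_i)e^{\mu_i}>0.
\end{equation}
\item For large $L$, the equation $-\Delta f+f=f^3$ has a solution $Q_L$ on $\T_L$, even in each variable, which differs from the periodization of $Q$ by $O(e^{-\kappa L})$ in every Sobolev norm. The eigenvalues $(\mu_{i,L})$ of $3q_\infty Q_L^2q_\infty$ converge to $(\mu_i)$ in $\ell^2$, and the three first ones are $3,1,1$.
\item On the unit sphere of $H^1(\T_L)$ one has $\int f^4\leqslant1/(4S)+o(1)$ as $L\to\infty$. For every $\delta>0$ there is $\delta'>0$ such that, for large $L$, the inequality $\int f^4\geqslant1/(4S+\delta')$ implies that $f$ is within $\delta$ of a translate of $\pm Q_L/\|Q_L\|_{H^1}$.
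\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{-1-} One has $KQ^2=3Q^2$ and $K(Q\partial_iQ)=Q\partial_iQ$. By the Birman--Schwinger principle there is no other eigenvalue in $[1,\infty[$. Replace $1-\Delta$ by $1+\varepsilon-\Delta$. The eigenvalue $1$ stays double, by rotation invariance. By first order perturbation theory it becomes
\[
1-\varepsilon\nu^{-2}\int(\partial_1Q)^2+O(\varepsilon^2)=1-\varepsilon S\nu^{-2}+O(\varepsilon^2).
\]
This gives (\ref{D}).

\pt{2} Let $\tilde Q$ be the periodization of $Q$. It solves the equation up to $O(e^{-\kappa L})$. We identify $L^2(\T_L)$ with $L^2([-L/2,L/2]^2)\subset L^2(\R^2)$. The operator $3\tilde Q(1-\Delta)^{-1}\tilde Q$ of the torus then converges to $K$ in Hilbert--Schmidt norm, by dominated convergence. It has the same non-zero spectrum as $3q_\infty\tilde Q^2q_\infty$. On functions which are even in each variable, $1$ is not an eigenvalue of $K$. The linearized equation is therefore invertible on this subspace of $H^1(\T_L)$, uniformly in $L$. The contraction principle gives $Q_L$, and elliptic regularity gives the higher norms.

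The Hilbert--Schmidt convergence persists with $Q_L$ in place of $\tilde Q$, and it implies the $\ell^2$ convergence of the eigenvalues. The equation for $Q_L$ and its derivatives show that $3,1,1$ are exact eigenvalues.

\pt{3} By averaging, there are a horizontal and a vertical strip of width $1$ which carry a part $O(1/L)$ of $\|f\|_{H^1}^2$. Cutting $f$ off inside these strips changes it by $O(L^{-1/2})$ in $H^1$. The resulting function can be regarded as a function on $\R^2$, supported in a square of side $L$. We apply to it the third fact recalled above. If it is close to a translate of $\pm Q/\|Q\|_{H^1}$, the centre of this translate lies far inside the square. By exponential decay, $f$ is then close to its periodization.
\end{proof}

\bigskip
\begin{center}REFERENCES\end{center}

\bib{B-D-W} N. Berglund, G. Di Ges\`u, H. Weber, An Eyring--Kramers law for the stochastic Allen--Cahn equation in dimension two, Electron. J. Probab. 22 (2017).
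\bib{B-F} G. Battle, P. Federbush, A phase cell cluster expansion for Euclidean field theories, Ann. Phys. 142 (1982), 95--139.
\bib{B-G} S. G. Bobkov, F. G\"otze, Exponential integrability and transportation cost related to logarithmic Sobolev inequalities, J. Funct. Anal. 163 (1999), 1--28.
\bib{B-G-M} D. C. Brydges, G. Guadagni, P. K. Mitter, Finite range decomposition of Gaussian processes, J. Stat. Phys. 115 (2004), 415--449.
\bib{B-L-Z} E. Br\'ezin, J.-C. Le Guillou, J. Zinn-Justin, Perturbation theory at large order I. The $\phi^{2N}$ interaction, Phys. Rev. D 15 (1977), 1544--1557.
\bib{B-P} E. Br\'ezin, G. Parisi, Critical exponents and large-order behavior of perturbation theory, J. Stat. Phys. 19 (1978), 269--292.
\bib{B-W} C. M. Bender, T. T. Wu, Anharmonic oscillator II. A study of perturbation theory in large order, Phys. Rev. D 7 (1973), 1620--1636.
\bib{Br} S. Breen, Leading large order asymptotics for $(\phi^4)_2$ perturbation theory, Comm. Math. Phys. 92 (1983), 179--194.
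\bib{C-C} C. G. Callan, S. Coleman, Fate of the false vacuum II. First quantum corrections, Phys. Rev. D 16 (1977), 1762--1768.
\bib{C-G-N-T} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, Spectra of linearized operators for NLS solitary waves, SIAM J. Math. Anal. 39 (2007), 1070--1111.
\bib{D-D-P} E. Delabaere, H. Dillinger, F. Pham, Exact semiclassical expansions for one-dimensional quantum oscillators, J. Math. Phys. 38 (1997), 6126--6184.
\bib{Di} J. Dimock, Asymptotic perturbation expansion in the $P(\phi)_2$ quantum field theory, Comm. Math. Phys. 35 (1974), 347--356.
\bib{E-M-S} J.-P. Eckmann, J. Magnen, R. S\'en\'eor, Decay properties and Borel summability for the Schwinger functions in $P(\phi)_2$ theories, Comm. Math. Phys. 39 (1975), 251--271.
\bib{G-R-S} F. Guerra, L. Rosen, B. Simon, Boundary conditions for the $P(\phi)_2$ Euclidean field theory, Ann. Inst. H. Poincar\'e A 25 (1976), 231--334.
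\bib{G-S-T} B. Gess, K. Seong, P. Tsatsoulis, Low temperature expansion for the Euclidean $\Phi^4_2$-measure, arXiv:2404.14539.
\bib{Ha} T. Harg\'e, Borel summation of the semi-classical expansion of the partition function associated to the Schr\"odinger equation, arXiv preprint (May 2013).
\bib{H-S} E. Harrell, B. Simon, The mathematical theory of resonances whose widths are exponentially small, Duke Math. J. 47 (1980), 845--902.
\bib{K-P} R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, Comm. Math. Phys. 103 (1986), 491--498.
\bib{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989), 243--266.
\bib{La} J. S. Langer, Theory of the condensation point, Ann. Phys. 41 (1967), 108--157.
\bib{Li} L. N. Lipatov, Divergence of the perturbation theory series and the quasiclassical theory, Sov. Phys. JETP 45 (1977), 216--223.
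\bib{Lio} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, Ann. Inst. H. Poincar\'e C 1 (1984), 109--145 and 223--283.
\bib{M-R} J. Magnen, V. Rivasseau, The Lipatov argument for $\phi^4_3$ perturbation theory, Comm. Math. Phys. 102 (1985), 59--88.
\bib{R-W} V. Rivasseau, Z. Wang, Corrected loop vertex expansion for $\phi^4_2$ theory, J. Math. Phys. 56 (2015), 062301.
\bib{S-S-V} M. Serone, G. Spada, G. Villadoro, $\lambda\phi^4$ theory I: the symmetric phase beyond NNNNNNNNLO, arXiv:1805.05882.
\bib{Si} B. Simon, The $P(\phi)_2$ Euclidean (quantum) field theory, Princeton University Press, 1974.
\bib{Sp} T. Spencer, The Lipatov argument, Comm. Math. Phys. 74 (1980), 273--280.

\end{document}
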